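\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\vphi}{\varphi}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\CLS}{C_{\mathrm{LS}}}
\newcommand{\CP}{C_{\mathrm{P}}}
\newcommand{\CG}{C_{\mathrm{G}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Concentration implies isoperimetry and strong data processing under the heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu$ be an arbitrary probability measure on $\RR^n$, and let $\mu_s$ be its convolution with a Gaussian of covariance $s\cdot\mathrm{Id}$. Suppose only that $1$-Lipschitz functions are subgaussian under $\mu$, with variance parameter $K$. We prove that for every $s>K$ the measure $\mu_s$ satisfies a Gaussian isoperimetric inequality, and that its log-Sobolev constant is at most $s(s+K)^2/(s-K)^2$. Both the constant and the range of $s$ are optimal, and no convexity or curvature assumption is made. Together with a converse inequality, this determines up to a universal factor the time at which the Kullback--Leibler strong data processing coefficient of $\mu$ drops to $1/2$, for every measure in every dimension. We also show that the log-Sobolev constant dominates all $\vphi$-Sobolev constants with $1/\vphi''$ concave, which answers a question of Klartag and Ordentlich.
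\end{abstract}

\section{Introduction}

Let $X\sim\mu$ be a random vector in $\RR^n$ and let $Z=(Z_1,\ldots,Z_n)$ be an independent standard Gaussian vector. For $s\geq 0$ we write $\mu_s$ for the law of $X+\sqrt{s}Z$, so that $s\mapsto\mu_s$ is the heat flow started at $\mu$. Given a smooth convex function $\vphi:(0,\infty)\to\RR$ vanishing at $1$ and a probability measure $\nu\ll\mu$, set
$$ D_\vphi(\nu\|\mu)=\int_{\RR^n}\vphi\left(\frac{d\nu}{d\mu}\right)d\mu, $$
with $\vphi(0)$ defined as a limit. The choice $\vphi(x)=x\log x$ gives the Kullback--Leibler (KL) divergence $D(\nu\|\mu)$, and $\vphi(x)=(x-1)^2$ gives the $\chi^2$-divergence. The \emph{strong data processing (SDPI) coefficient} $\eta_\vphi(\mu,s)$ is the least $\eta\geq0$ such that
$$ D_\vphi(\nu_s\|\mu_s)\leq \eta\cdot D_\vphi(\nu\|\mu) $$
whenever $D_\vphi(\nu\|\mu)<\infty$. It is at most one, and it is non-increasing in $s$. Following Klartag and Ordentlich \cite{KO}, we call
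$$ s^{\KL}_\mu=\inf\{s>0\,:\,\eta_{\KL}(\mu,s)\leq 1/2\} $$
the \emph{KL half-blurring time} of $\mu$. Our aim is to identify the property of $\mu$ that governs this quantity.

\medskip
Recall that the \emph{log-Sobolev constant} $\CLS(\mu)$ is the least $C\in[0,\infty]$ such that
\begin{equation}
\int f^2\log f^2\,d\mu\leq 2C\int|\nabla f|^2d\mu
\label{eq_lsi}
\end{equation}
for all locally Lipschitz $f$ with $\int f^2d\mu=1$. Here $|\nabla f|$ is the local Lipschitz constant. The \emph{Poincar\'e constant} $\CP(\mu)$ is the best constant in $\Var_\mu(f)\leq C\int|\nabla f|^2d\mu$, and $\CP\leq\CLS$. It is shown in \cite{KO} that
\begin{equation}
\eta_{\KL}(\mu,s)\leq \frac{1}{1+s/\CLS(\mu)},
\label{eq_KO}
\end{equation}
and, subject to a regularity conjecture stated there, that $s_\mu^{\KL}$ is of the order of $\CLS(\mu)$ when $\mu$ is log-concave. According to recent preprints \cite{BKa,BKL,OAI,SZ}, both $\CP$ and $\CLS$ of a log-concave measure are in turn determined by its linear marginals.

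Neither description survives without log-concavity. A measure with two atoms has a finite half-blurring time and an infinite log-Sobolev constant. In the other direction, the measure $\mu=\frac12\delta_0+\frac12\mathcal N(0,\mathrm{Id})$ has uniformly subgaussian linear marginals, but $\eta_{\KL}(\mu,s)\to1$ as $n\to\infty$ for each fixed $s$, because $|X+\sqrt sZ|$ reveals whether $X=0$.

\medskip
We will see that for general measures the relevant property is concentration of Lipschitz functions. The \emph{Gaussian concentration constant} $\CG(\mu)$ is the least $K\in[0,\infty]$ such that every $1$-Lipschitz $f:\RR^n\to\RR$ is integrable and satisfies
\begin{equation}
\EE e^{\lambda(f(X)-\EE f(X))}\leq e^{K\lambda^2/2}\qquad\qquad(\lambda\in\RR).
\label{eq_conc}
\end{equation}
Write $\Phi$ for the standard normal distribution function, $\gamma=\Phi'$ for its density, and $A_r$ for the open $r$-neighborhood of a set $A$. A probability measure $\pi$ satisfies the \emph{Gaussian isoperimetric inequality with constant $L$} if
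\begin{equation}
\pi(A_r)\geq\Phi\left(\Phi^{-1}(\pi(A))+\frac rL\right)
\label{eq_iso}
\end{equation}
for all Borel sets $A$ and all $r>0$. The following facts are classical, and \cite{BGL} is a general reference.

\begin{itemize}
\item A Gaussian measure of covariance $s\cdot\mathrm{Id}$ satisfies (\ref{eq_iso}) with $L=\sqrt s$. This is the theorem of Borell \cite{Bo} and of Sudakov and Tsirelson \cite{ST}.
\item If $\pi$ has a smooth positive density and satisfies (\ref{eq_iso}), then $\CLS(\pi)\leq L^2$. Indeed, (\ref{eq_iso}) implies Bobkov's functional inequality with the same constant \cite{BM}, and (\ref{eq_lsi}) follows by a limiting argument of Beckner, see \cite{Le00}.
\item $\CG(\mu)\leq\CLS(\mu)$, by Herbst's argument.
\item No reverse inequality holds. Any measure supported in a set of diameter $d$ has $\CG(\mu)\leq d^2/4$, so concentration does not even imply a Poincar\'e inequality.
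\item The log-Sobolev constant of a product is the largest log-Sobolev constant of a factor. This is false for $\CG$. The uniform measure on $\{-1,1\}^n$ has $\CG\geq c\sqrt n$, as one sees from the distance to its subset $\{\sum_i x_i\leq0\}$.
\end{itemize}

\subsection{Main results on isoperimetry}

Our main theorem says that the heat flow turns the weakest of these three properties into the strongest, at a cost that can be computed exactly.

\begin{theorem}
Let $0<K<s$ and let $\mu$ be any probability measure on $\RR^n$ with $\CG(\mu)\leq K$. Then $\mu_s$ satisfies the Gaussian isoperimetric inequality (\ref{eq_iso}) with
$$ L=\sqrt s\cdot\frac{s+K}{s-K}. $$
In particular,
\begin{equation}
\CLS(\mu_s)\leq s\left(\frac{s+K}{s-K}\right)^2.
\label{eq_main}
\end{equation}
The right-hand side of (\ref{eq_main}) is the supremum of $\CLS(\mu_s)$ over all $\mu$ with $\CG(\mu)\leq K$, already when $n=1$. For $0<s\leq K$ this supremum is infinite.
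\label{thm_main}
\end{theorem}

The proof rests on a comparison principle that needs no hypothesis on $\mu$. It reduces the isoperimetric problem for $\mu_s$, with no loss in the constants, to half-lines under the heat flows of the one-dimensional Lipschitz images of $\mu$.

\begin{theorem}
Let $X\sim\mu$ be any random vector in $\RR^n$, let $s>0$, and let $A$ be a Borel set with $0<\mu_s(A)<1$. Then there is a $1$-Lipschitz function $f:\RR^n\to\RR$ such that $W=f(X)+\sqrt sZ_1$ satisfies
$$ \mu_s(A)=\PP(W\leq0)\qquad\text{and}\qquad\mu_s(A_r)\geq\PP(W\leq r)\quad\text{for all }r>0. $$
\label{thm_red}
\end{theorem}

Since log-Sobolev inequalities tensorize, (\ref{eq_main}) remains true when $\mu$ is a product of any number of measures, each with $\CG\leq K$. Thus Gaussian concentration tensorizes once noise is added.

Theorem \ref{thm_main} also has consequences in which no noise appears. Let $M$ be a tensor of order $k$ on $\RR^n$ and let $\mathcal J=\{J_1,\ldots,J_l\}$ be a partition of $\{1,\ldots,k\}$. Write $\|M\|_{\mathcal J}$ for the norm of $M$ as an $l$-linear form on the Euclidean spaces $(\RR^n)^{\otimes J_1},\ldots,(\RR^n)^{\otimes J_l}$.

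\begin{corollary}
Let $X\sim\mu$ with $\CG(\mu)\leq K$. For every polynomial $R$ of degree at most $d$ and every $p\geq2$,
\begin{equation}
\|R(X)-\EE R(X)\|_p\leq C_d\sum_{k=1}^dK^{k/2}\sum_{\mathcal J}p^{|\mathcal J|/2}\,\|\EE\nabla^kR(X)\|_{\mathcal J},
\label{eq_poly}
\end{equation}
where $\mathcal J$ runs over the partitions of $\{1,\ldots,k\}$ and $C_d$ depends only on $d$.
\label{cor_poly}
\end{corollary}

Adamczak and Wolff \cite{AW} proved (\ref{eq_poly}) under a family of Sobolev inequalities that holds when $\CLS(\mu)\leq K$. For $d=2$, Adamczak \cite{Ad} derived the Hanson--Wright inequality from concentration alone, and even from concentration of convex functions.

\subsection{Main results on KL-divergence}

The next theorem replaces the log-Sobolev constant in (\ref{eq_KO}) by the concentration constant.

\begin{theorem}
Let $0<K<s$ and let $\mu$ be any probability measure on $\RR^n$ with $\CG(\mu)\leq K$. Then
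\begin{equation}
\eta_{\KL}(\mu,s)\leq\frac Ks\exp\left(2\cdot\frac{s-K}{s+K}\right)<\min\left\{1,\frac{e^2K}{s}\right\}.
\label{eq_sdpi}
\end{equation}
On the other hand, for all $K,s>0$ the supremum of $\eta_{\KL}(\mu,s)$ over measures on $\RR$ with $\CG(\mu)\leq K$ is at least $\min\{1,K/s\}$.
\label{thm_sdpi}
\end{theorem}

Thus the threshold $s=K$ and the rate $K/s$ are optimal. We have not determined the exact value of the supremum.

It is instructive to compare (\ref{eq_sdpi}) with the standard coupling bound $D(\nu_s\|\mu_s)\leq W_2^2(\nu,\mu)/(2s)$. The latter gives $\eta_{\KL}(\mu,s)\leq K/s$ when $\mu$ satisfies Talagrand's inequality $W_2^2\leq2KD$. By a theorem of Gozlan \cite{Go}, that hypothesis amounts to $\CG(\mu^{\otimes m})\leq K$ for \emph{all} $m$. Theorem \ref{thm_sdpi} requires it only for $m=1$.

\medskip
In the converse direction, any strict contraction forces a log-Sobolev inequality at all later times.

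\begin{theorem}
Let $\mu$ be any probability measure on $\RR^n$, and let $0<s<t$. If $\eta_{\KL}(\mu,s)<1$, then
$$ \CLS(\mu_t)\leq\frac{t^2}{(t-s)\,(1-\eta_{\KL}(\mu,s))}. $$
\label{thm_conv}
\end{theorem}

The two theorems together describe the half-blurring time of every measure.

\begin{corollary}
For any probability measure $\mu$ on $\RR^n$, put $\tau(\mu)=\inf_{r\geq0}\,(r+\CG(\mu_r))$. Then
\begin{equation}
\frac1{10}\,\tau(\mu)\leq s_\mu^{\KL}\leq11\,\tau(\mu).
\label{eq_blur}
\end{equation}
Moreover, contraction and the log-Sobolev inequality begin at exactly the same time:
\begin{equation}
\inf\{s>0\,:\,\eta_{\KL}(\mu,s)<1\}=\inf\{s>0\,:\,\CLS(\mu_s)<\infty\}.
\label{eq_thr}
\end{equation}
\label{cor_blur}
\end{corollary}

The infimum over $r$ cannot be dropped. For the uniform measure on $\{-1,1\}^n$ the constant $\CG$ is unbounded in $n$, whereas $\tau$ is bounded, by Theorem \ref{thm_main} and tensorization.

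\subsection{Main results on general divergences}

Call $\vphi:(0,\infty)\to\RR$ \emph{admissible} if it is smooth, $\vphi(1)=0$, $\vphi''>0$ and $1/\vphi''$ is concave. This class, studied by Chafa\"i \cite{Ch}, contains $x\log x$, $(x-1)^2$ and $x^\lambda-1$ for $1<\lambda<2$. The \emph{$\vphi$-Sobolev constant} $C_\vphi(\mu)$ is the least $C$ such that
$$ \int\vphi(f)\,d\mu\leq\frac C2\int\vphi''(f)|\nabla f|^2d\mu $$
for all locally Lipschitz $f>0$ with $\int fd\mu=1$. Klartag and Ordentlich observed that $\CP$ is the smallest of these constants, and asked whether $\CLS$ is extremal as well \cite[Section 5]{KO}. It is.

\begin{theorem}
For every probability measure $\mu$ on $\RR^n$ and every admissible $\vphi$,
$$ C_\vphi(\mu)\leq\CLS(\mu). $$
Furthermore, the bound (\ref{eq_sdpi}) holds for $\eta_\vphi(\mu,s)$ whenever $\CG(\mu)\leq K$ and $0<K<s$.
\label{thm_phi}
\end{theorem}

\subsection{Related Work}

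The passage from concentration to isoperimetry under a lower curvature bound is due to E.~Milman \cite{Mi}. It was preceded by Wang's criterion \cite{Wa} for the log-Sobolev inequality, and Ledoux \cite{Le11} later gave semigroup proofs, which combine concentration with a reverse isoperimetric inequality for the heat kernel. Our proof of Theorem \ref{thm_red} is indebted to this idea. These results do not apply to $\mu_s$, whose potential has a Hessian that is bounded from above, but admits no lower bound in terms of $s$ and $\CG(\mu)$. The Lipschitz property used in Theorem \ref{thm_red} is the Gaussian shift inequality, see Bakry and Ledoux \cite{BL} and Kuelbs and Li \cite{KL}. The sharp constant in Theorem \ref{thm_main} comes from a one-dimensional inequality, Lemma \ref{lem_1d}, which we have not seen elsewhere.

\medskip
Log-Sobolev inequalities for Gaussian convolutions were studied by Zimmermann \cite{Zi}, by Wang and Wang \cite{WW}, and by Bardet, Gozlan, Malrieu and Zitt \cite{BGMZ}. Chen, Chewi and Niles-Weed \cite{CCN} obtained dimension-free bounds when $X$ is bounded or has a subgaussian Euclidean norm, and Mikulincer and Shenfeld \cite{MS} constructed Lipschitz transport maps in the bounded case. These bounds are expressed through the size of $|X|$. For an isotropic vector they are of order $s$ only when $s$ is at least of order $n$, even if $\CG(\mu)$ is of order one. Block, Jia, Polyanskiy and Rakhlin \cite{BJPR} showed that on the line the log-Sobolev inequality may fail when the noise variance is below the subgaussian parameter. The two-point measures in Section \ref{sec_opt} are of the kind considered there.

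\medskip
Contraction of divergences under the simultaneous heat flow, assuming a log-Sobolev or Poincar\'e inequality, appears in \cite{KO} and in the analysis of the proximal sampler by Chen, Chewi, Salim and Wibisono \cite{CCSW}. In the log-concave case, proofs of the Kannan--Lov\'asz--Simonovits conjecture were given in \cite{BKa,BKL,SZ}, and a proof of its log-Sobolev analogue, conjectured by Bizeul, in \cite{OAI}. None of these results is used below. Our proof of Theorem \ref{thm_conv} starts from the F\"ollmer drift, as in Lehec's proof \cite{Leh} of the Gaussian log-Sobolev inequality. It then postpones part of the drift, in the spirit of the coupling of Arnaudon, Thalmaier and Wang \cite{ATW}.

\medskip
The rest of the paper contains the proofs.

\section{Isoperimetry and one-dimensional images}

Throughout, $P_sg(x)=\EE g(x+\sqrt sZ)$ is the heat semigroup, so that $\int g\,d\mu_s=\int P_sg\,d\mu$.

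\subsection{Proof of Theorem \ref{thm_red}}

By scaling we may take $s=1$. Both $A$ and its complement have positive Lebesgue measure, and so
$$ a(x)=\Phi^{-1}\big(\PP(x+Z\in A)\big) $$
is finite for all $x\in\RR^n$. Let us check that $a$ is $1$-Lipschitz. Fix $x$ and $h\neq0$. The set $B=A-x$ and the half-space $H=\{z:z\cdot h\geq-a(x)|h|\}$ have the same Gaussian measure, and
$$ \big(1_H(z)-1_B(z)\big)\big(e^{z\cdot h}-e^{-a(x)|h|}\big)\geq0\qquad\qquad(z\in\RR^n). $$
Hence $\EE 1_B(Z)e^{Z\cdot h}\leq\EE 1_H(Z)e^{Z\cdot h}$. After multiplication by $e^{-|h|^2/2}$ this reads
$$ \PP(h+Z\in B)\leq\PP(h+Z\in H)=\Phi(a(x)+|h|), $$
that is, $a(x+h)\leq a(x)+|h|$.

By the Gaussian isoperimetric theorem, $\PP(x+Z\in A_r)\geq\Phi(a(x)+r)$ for every $x$. Averaging over $x\sim\mu$ gives
$$ \mu_1(A)=\EE\Phi(a(X)),\qquad\qquad\mu_1(A_r)\geq\EE\Phi(a(X)+r). $$
Since $\EE\Phi(a(X)+r)=\PP(Z_1-a(X)\leq r)$, the function $f=-a$ has the required properties. \qed

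\subsection{The one-dimensional inequality}

\begin{lemma}
Let $0<\rho<1$, and let $T$ be a real random variable, independent of $Z_1$, such that
\begin{equation}
\EE e^{\lambda T}\leq e^{\rho\lambda^2/2}\qquad\qquad(\lambda\in\RR).
\label{eq_subg}
\end{equation}
Set $F(y)=\PP(T+Z_1\leq y)$ and $w=\Phi^{-1}\circ F$. Then for all $y\in\RR$ and $r>0$,
\begin{equation}
w(y+r)-w(y)\geq\frac{1-\rho}{1+\rho}\cdot r.
\label{eq_1d}
\end{equation}
\label{lem_1d}
\end{lemma}

\begin{proof}
We may assume that $T$ takes finitely many values. Indeed, let $T_j$ be the conditional expectations of $T$ with respect to finite $\sigma$-algebras increasing to $\sigma(T)$. They satisfy (\ref{eq_subg}) by Jensen's inequality, and they converge to $T$ almost surely. Thus $\EE\Phi(y-T_j)\to F(y)$ for every $y$, and (\ref{eq_1d}) passes to the limit.

Let $p(y)=\EE\gamma(y-T)$ be the density of $T+Z_1$. The function $w$ is smooth and
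\begin{equation}
w'=\frac{p}{\gamma(w)}>0,\qquad\qquad\log w'=\log(\sqrt{2\pi}\,p)+\frac{w^2}2.
\label{eq_w}
\end{equation}
As $y\to+\infty$ the largest value of $T$ dominates, so that $p(y)\sim y(1-F(y))$ and $\log(1-F(y))\sim-y^2/2$. The second relation gives $w(y)\sim y$, and hence $\gamma(w)\sim w(1-\Phi(w))\sim y(1-F(y))$. Therefore $w'\to1$ at $+\infty$, and by symmetry also at $-\infty$.

Suppose that (\ref{eq_1d}) fails. Then $w'$ attains its minimum $m$ at some point $y$, and $0<m<(1-\rho)/(1+\rho)$. Equivalently,
$$ \rho<\sigma,\qquad\text{where}\quad\sigma=\frac{1-m}{1+m}. $$
From now on $w$ and $p$ stand for their values at this point. Put $M=-2\log m>0$. By (\ref{eq_w}),
\begin{equation}
-2\log(\sqrt{2\pi}\,p)=w^2+M.
\label{eq_level}
\end{equation}

Consider the conditional law of $T$ given $T+Z_1=y$. Its density with respect to the law of $T$ is $t\mapsto\gamma(y-t)/p$. Let $b$ be its mean, $v$ its variance, and $H\geq0$ its KL divergence from the law of $T$. Differentiation shows that $(\log p)'=b-y$ and $(\log p)''=v-1$. At the minimum point we have $w''=0$ and $(\log w')''\geq0$, so (\ref{eq_w}) yields
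\begin{equation}
b=y-mw\qquad\text{and}\qquad v\geq1-m^2.
\label{eq_crit}
\end{equation}
We now bound $b^2$ from above and from below.

\medskip
\emph{Upper bound.} By (\ref{eq_level}) and (\ref{eq_crit}),
$$ 2H=-2\log(\sqrt{2\pi}\,p)-(y-b)^2-v\leq(1-m^2)(w^2-1)+M. $$
The variational formula for the KL divergence and (\ref{eq_subg}) give $\lambda b\leq H+\rho\lambda^2/2$ for all $\lambda$. Hence $b^2\leq2\rho H\leq2\sigma H$. As $\sigma(1-m^2)=(1-m)^2$, we obtain
\begin{equation}
b^2\leq(1-m)^2(w^2-1)+\sigma M.
\label{eq_up}
\end{equation}

\emph{Lower bound.} Condition (\ref{eq_subg}) implies $\EE T=0$ and $\EE T^2\leq\rho$. By (\ref{eq_level}) and Jensen's inequality,
$$ w^2+M=-2\log\EE e^{-(y-T)^2/2}\leq\EE(y-T)^2\leq y^2+\sigma. $$
We insert this into the identity
$$ (y-mw)^2=(1-m)^2w^2+(1-m)(y^2-w^2)+m(y-w)^2 $$
and use (\ref{eq_crit}) to get
\begin{equation}
b^2\geq(1-m)^2w^2+(1-m)(M-\sigma).
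\label{eq_low}
\end{equation}

When (\ref{eq_up}) and (\ref{eq_low}) are compared, the terms containing $w$ cancel. What remains is
$$ (1-m-\sigma)(M+1-m)\leq0. $$
Since $0<m<1$, both factors are positive. This contradiction proves the lemma.
\end{proof}

\subsection{Proof of the inequalities in Theorem \ref{thm_main}}

Inequality (\ref{eq_iso}) is trivial when $\mu_s(A)\in\{0,1\}$. Otherwise, let $f$ and $W$ be given by Theorem \ref{thm_red}. By (\ref{eq_conc}), the variable $T=(f(X)-\EE f(X))/\sqrt s$ satisfies (\ref{eq_subg}) with $\rho=K/s$. Put $y=-\EE f(X)/\sqrt s$. In the notation of Lemma \ref{lem_1d} we have $\PP(W\leq r)=F(y+r/\sqrt s)$, and so
$$ \Phi^{-1}(\mu_s(A_r))-\Phi^{-1}(\mu_s(A))\geq w\left(y+\frac r{\sqrt s}\right)-w(y)\geq\frac{s-K}{s+K}\cdot\frac r{\sqrt s}. $$
This is (\ref{eq_iso}) with the stated constant. The density of $\mu_s$ is smooth and positive, so (\ref{eq_main}) follows. \qed

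\begin{remark}
Only two properties of the Gaussian kernel were used. Let $(\pi_x)$ be any Markov kernel such that each $\pi_x$ satisfies (\ref{eq_iso}) with $L=\sqrt\alpha$, and such that the functions $x\mapsto\Phi^{-1}(\pi_x(A))$ are $\beta^{-1/2}$-Lipschitz. If $\CG(\mu)\leq K<\beta$, the same proof shows that $\int\pi_x\,d\mu(x)$ satisfies (\ref{eq_iso}) with $L=\sqrt\alpha\,(\beta+K)/(\beta-K)$.

For example, by \cite{BL} and \cite[Chapter 8]{BGL}, the heat kernel at time $t$ of a complete weighted manifold with Bakry--\'Emery curvature at least $-\kappa<0$ has these properties with $\beta=(1-e^{-2\kappa t})/\kappa$ and $\alpha=\beta/(1-\kappa\beta)$. Taking $\mu$ to be the invariant measure, we recover Milman's implication \cite{Mi} from (\ref{eq_conc}) to (\ref{eq_iso}) when $K\kappa<1$, with
$$ L^2=\inf_{K<\beta<1/\kappa}\ \frac{\beta}{1-\kappa\beta}\left(\frac{\beta+K}{\beta-K}\right)^2. $$
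\end{remark}

When $n=1$, Lemma \ref{lem_1d} says that $\mu_s$ is an $L$-Lipschitz image of the standard Gaussian measure. We do not know whether anything like this holds in high dimension.

\begin{question}
If $\CG(\mu)\leq1$, is $\mu_2$ the image of a standard Gaussian measure under a map whose Lipschitz constant is bounded by a universal constant?
\end{question}

\subsection{Optimality in Theorems \ref{thm_main} and \ref{thm_sdpi}}
\label{sec_opt}

By scaling take $s=1$, and put $\rho=\min\{K,1\}$. For large $d>0$ consider
$$ \mu=(1-q)\delta_0+q\delta_d,\qquad\text{where}\quad\frac q{1-q}=e^{-d^2/(2\rho)}. $$
The Kearns--Saul inequality, see \cite{BKo}, states that a Bernoulli variable $\xi$ of mean $q<1/2$ satisfies
$$ \EE e^{\lambda(\xi-q)}\leq\exp\left(\frac{(1-2q)\lambda^2}{4\log((1-q)/q)}\right)\qquad\qquad(\lambda\in\RR). $$
In our case the right-hand side is at most $\exp(\rho\lambda^2/(2d^2))$. If $f$ is $1$-Lipschitz, then $f(X)-\EE f(X)=c(\xi-q)$ with $|c|\leq d$. Hence $\CG(\mu)\leq\rho\leq K$.

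The density of $\mu_1$ is
\begin{equation}
p(y)=q\,\gamma(y-d)\left(1+e^{-d(y-y_0)}\right),\qquad\text{where}\quad y_0=\frac{1+\rho}{2\rho}\,d.
\label{eq_two}
\end{equation}
As $d\to\infty$ with $\rho$ fixed, we have uniformly on $[y_0+1,y_0+2]$
$$ -\log p=\frac{y_0^2}2+O(d),\qquad\qquad-(\log p)'=y_0-d+O(1). $$
Fix a smooth function $\theta$ supported in $[1,2]$ with $\int\theta^2=1$, and let $f(y)=\theta(y-y_0)/\sqrt{p(y)}$. Then $\int f^2d\mu_1=1$, and
$$ \int f^2\log f^2\,d\mu_1=\frac{y_0^2}2+O(d),\qquad\qquad2\int(f')^2d\mu_1=\frac{(y_0-d)^2}2+O(d). $$
Since $y_0-d=(1-\rho)d/(2\rho)$, the ratio of these two quantities tends to $(1+\rho)^2/(1-\rho)^2$ if $\rho<1$, and to infinity if $\rho=1$. This completes the proof of Theorem \ref{thm_main}.

Next take $\nu=\delta_d$. Then $D(\nu\|\mu)=\log(1/q)=d^2/(2\rho)+o(1)$, while (\ref{eq_two}) gives
$$ D(\nu_1\|\mu_1)=\log\frac1q-\EE\log\left(1+e^{d(y_0-d)-dZ_1}\right)=\frac{d^2}{2\rho}-d(y_0-d)+O(d)=\frac{d^2}2+O(d). $$
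Thus $\eta_{\KL}(\mu,1)\geq\rho-o(1)$, which is the last assertion of Theorem \ref{thm_sdpi}. \qed

\subsection{Proof of Corollary \ref{cor_poly}}

We use the result of \cite{AW} in the following form: (\ref{eq_poly}) holds for every random vector whose log-Sobolev constant is at most $K$.

We may assume $K>0$. Let $s=2K$ and $Y=X+\sqrt sZ$. By Theorem \ref{thm_main}, $Y$ has log-Sobolev constant at most $18K$. The finite sum
$$ \tilde R=\sum_{j\geq0}\frac{(-s/2)^j}{j!}\,\Delta^jR $$
is a polynomial of degree at most $d$ with $P_s\tilde R=R$. Thus $R(X)=\EE[\tilde R(Y)\,|\,X]$, and Jensen's inequality gives
$$ \|R(X)-\EE R(X)\|_p\leq\|\tilde R(Y)-\EE\tilde R(Y)\|_p. $$
Derivatives commute with $P_s$, so $\EE\nabla^k\tilde R(Y)=\EE\nabla^kR(X)$ for all $k$. It remains to apply \cite{AW} to $\tilde R(Y)$. \qed

\section{Comparison of $\vphi$-Sobolev and log-Sobolev constants}

Let $\vphi$ be admissible, and write
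$$ \Ent^\vphi_\mu(f)=\int\vphi(f)\,d\mu-\vphi\left(\int fd\mu\right). $$
Subtracting $\vphi'(1)(x-1)$ from $\vphi$ changes none of the quantities $D_\vphi$, $C_\vphi$ and $\Ent^\vphi$. We may therefore assume that $\vphi$ is non-negative, decreasing on $(0,1]$ and increasing on $[1,\infty)$.

\begin{lemma}
If $f$ is locally Lipschitz and takes values in a compact subset of $(0,\infty)$, and if $\CLS(\mu)<\infty$, then
$$ \Ent^\vphi_\mu(f)\leq\frac{\CLS(\mu)}2\int\vphi''(f)|\nabla f|^2d\mu. $$
\label{lem_phi}
\end{lemma}

\begin{proof}
Let $\psi$ be the inverse of the increasing function $x\mapsto\int_1^x\sqrt{\vphi''}$. It is defined on an open interval $I$. Write $f=\psi(g)$, so that $g$ takes values in a compact interval $[g_0,g_1]\subset I$ and
$$ |\nabla g|^2=\vphi''(f)|\nabla f|^2. $$
Put $a=\psi'>0$ and $h=1/\vphi''$. Differentiating $a^2=h(\psi)$ gives $a'=h'(\psi)/2$. Since $h$ is concave, so is $a$.

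For $m,z\in I$ define
\begin{equation}
B(z,m)=\vphi(\psi(z))-\vphi(\psi(m))-\vphi'(\psi(m))\big(\psi(z)-\psi(m)\big)=\int_m^z\int_u^z\frac{a(v)}{a(u)}\,dv\,du.
\label{eq_breg}
\end{equation}
The second equality is Taylor's formula followed by the change of variables $\psi$. By convexity of $\vphi$,
\begin{equation}
\Ent_\mu^\vphi(f)\leq\int B(g,m)\,d\mu\qquad\text{for every }m\in I.
\label{eq_var}
\end{equation}

Fix $m$, and set $k=k(m)=a'(m)/a(m)$ and $\ell(z)=1+k(z-m)$. By concavity, $0<a\leq a(m)\ell$ on $I$. If $v\in I$ and $u=(1-\theta)m+\theta v$ with $0\leq\theta\leq1$, then
$$ a(u)\geq(1-\theta)a(m)+\theta a(v)\geq\frac{a(v)}{\ell(v)}\big(1-\theta+\theta\ell(v)\big)=\frac{a(v)}{\ell(v)}\,\ell(u). $$
Whether $z>m$ or $z<m$, the double integral in (\ref{eq_breg}) is the integral of a positive function over a triangle on which $u$ lies between $m$ and $v$. Consequently,
\begin{equation}
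B(z,m)\leq\int_m^z\int_u^z\frac{\ell(v)}{\ell(u)}\,dv\,du=
\begin{cases}
\dfrac{\ell(z)^2\log\ell(z)^2-\ell(z)^2+1}{4k^2}, & k\neq0,\\[2mm]
(z-m)^2/2, & k=0.
\end{cases}
\label{eq_tangent}
\end{equation}

It remains to choose $m$. The function
$$ m\mapsto\int(g-m)\big(2+k(m)(g-m)\big)\,d\mu $$
is continuous, and the second factor in the integrand equals $1+\ell(g)>0$. Hence this function is non-negative at $g_0$ and non-positive at $g_1$. Let $m$ be one of its zeros.

If $k\neq0$, this choice means that $\int\ell(g)^2d\mu=1$. By (\ref{eq_var}), (\ref{eq_tangent}) and (\ref{eq_lsi}),
$$ \Ent^\vphi_\mu(f)\leq\frac1{4k^2}\int\ell(g)^2\log\ell(g)^2\,d\mu\leq\frac{\CLS(\mu)}2\int|\nabla g|^2d\mu. $$
If $k=0$, it means that $m=\int g\,d\mu$. Then $\Ent_\mu^\vphi(f)\leq\Var_\mu(g)/2$, and we conclude because $\CP(\mu)\leq\CLS(\mu)$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm_phi}]
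We may assume that $\CLS(\mu)<\infty$. Let $f>0$ be locally Lipschitz with $\int fd\mu=1$, and consider the truncations
\begin{equation}
f^{(j)}=\min\{j,\max\{1/j,f\}\}.
\label{eq_trunc}
\end{equation}
We have $\vphi''(f^{(j)})|\nabla f^{(j)}|^2\leq\vphi''(f)|\nabla f|^2$ pointwise, and $\int f^{(j)}d\mu\to1$. Apply Lemma \ref{lem_phi} to $f^{(j)}$ and use Fatou's lemma.
\end{proof}

\section{Contraction coefficients and blurring times}

\subsection{Proof of the upper bounds in Theorems \ref{thm_sdpi} and \ref{thm_phi}}

For a $\mu$-integrable function $f$ and $t>0$, let $f_t$ be the density of $(f\mu)_t$ divided by the density of $\mu_t$. Thus $f_t(y)=\EE[f(X)\,|\,X+\sqrt tZ=y]$. We need the de Bruijn identity of \cite{KO} only for bounded densities. A proof in this setting is given in the appendix.

\begin{lemma}
Let $\vphi$ be admissible and let $f$ be a Borel function with values in a compact subset of $(0,\infty)$. Then for $0<a<b$,
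$$ \Ent^\vphi_{\mu_a}(f_a)-\Ent^\vphi_{\mu_b}(f_b)=\frac12\int_a^b\int\vphi''(f_t)|\nabla f_t|^2d\mu_t\,dt. $$
\label{lem_db}
\end{lemma}

\begin{proposition}
Let $0<a<b$, and let $C:(a,b]\to(0,\infty)$ be continuous with $\CLS(\mu_t)\leq C(t)$ on $(a,b]$. Then for every admissible $\vphi$,
$$ \eta_\vphi(\mu,b)\leq\exp\left(-\int_a^b\frac{dt}{C(t)}\right). $$
\label{prop_int}
\end{proposition}

\begin{proof}
Denote the right-hand side by $\eta$. Let $f$ be as in Lemma \ref{lem_db}, and put $H(t)=\Ent^\vphi_{\mu_t}(f_t)$. By Lemmas \ref{lem_db} and \ref{lem_phi}, $H$ is absolutely continuous on $[a,b]$ and $H'\leq-H/C$ almost everywhere. Together with Jensen's inequality this gives
\begin{equation}
\Ent^\vphi_{\mu_b}(f_b)\leq\eta\, H(a)\leq\eta\,\Ent^\vphi_\mu(f).
\label{eq_bdd}
\end{equation}
Now let $f=d\nu/d\mu$ be any probability density, and apply (\ref{eq_bdd}) to the truncations (\ref{eq_trunc}). With our normalization $0\leq\vphi(f^{(j)})\leq\vphi(f)$, so $\Ent^\vphi_\mu(f^{(j)})\leq D_\vphi(\nu\|\mu)$. By dominated convergence, $(f^{(j)})_b\to d\nu_b/d\mu_b$ pointwise and $\int f^{(j)}d\mu\to1$. Fatou's lemma yields $D_\vphi(\nu_b\|\mu_b)\leq\eta\,D_\vphi(\nu\|\mu)$.
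\end{proof}

Suppose that $\CG(\mu)\leq K<s$. By Theorem \ref{thm_main} we may apply Proposition \ref{prop_int} on $(K,s]$ with
$$ \frac1{C(t)}=\frac{(t-K)^2}{t(t+K)^2}=\frac1t-\frac{4K}{(t+K)^2}. $$
The integral of this positive function over $(K,s]$ equals
$$ \log\frac sK-2\cdot\frac{s-K}{s+K}. $$
This proves (\ref{eq_sdpi}) for every admissible $\vphi$, and completes the proofs of Theorems \ref{thm_sdpi} and \ref{thm_phi}. \qed

\subsection{Proof of Theorem \ref{thm_conv}}

For the $\chi^2$-divergence the corresponding statement is immediate. Maximal correlation is symmetric in its two arguments, so the Gaussian Poincar\'e inequality gives
$$ \Var_{\mu_s}(g)\leq s\int|\nabla g|^2d\mu_s+\Var_\mu(P_sg)\leq s\int|\nabla g|^2d\mu_s+\eta_{\chi^2}(\mu,s)\,\Var_{\mu_s}(g). $$
The KL coefficient has no such symmetry. We use instead the following strengthening of the Gaussian log-Sobolev inequality, to which it reduces as $s\to0$.

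\begin{lemma}
Let $g:\RR^n\to(0,\infty)$ be smooth and constant outside a compact set. For $0<s<t$ we have, pointwise,
\begin{equation}
P_t(g\log g)\leq P_tg\cdot P_s(\log P_{t-s}g)+\frac{t^2}{2(t-s)}\,P_t\left(\frac{|\nabla g|^2}g\right).
\label{eq_local}
\end{equation}
\label{lem_local}
\end{lemma}

\begin{proof}
Fix $x\in\RR^n$. The function $U(r,y)=\log P_{t-r}g(y)$ is bounded on $[0,t]\times\RR^n$ together with its derivatives, and
\begin{equation}
\partial_rU+\tfrac12\Delta U=-\tfrac12|\nabla U|^2.
\label{eq_hj}
\end{equation}
Let $(B_r)$ be a standard Brownian motion, and let $Y$ solve
$$ Y_r=x+B_r+\int_0^ru_q\,dq,\qquad\qquad u_r=\nabla U(r,Y_r). $$
By Girsanov's theorem, $Y_r$ has density $P_{t-r}g/P_tg(x)$ with respect to the law of $x+B_r$. The Cauchy--Schwarz inequality shows that $|\nabla P_{t-r}g|^2/P_{t-r}g\leq P_{t-r}(|\nabla g|^2/g)$. Therefore
$$ \EE|u_r|^2\leq J\quad\text{for all }r\in[0,t],\qquad\text{where}\quad J=\frac{P_t(|\nabla g|^2/g)(x)}{P_tg(x)}. $$

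We now build a process that reaches the same endpoint and has no drift before time $s$. For $s\leq r\leq t$ put
$$ \tilde u_r=u_r+\frac1{t-s}\int_0^su_q\,dq,\qquad\qquad\tilde Y_r=x+B_r+\int_s^r\tilde u_q\,dq. $$
The process $\tilde u$ is bounded and adapted, $\tilde Y_s=x+B_s$, and $\tilde Y_t=Y_t$. By the triangle inequality in $L^2$ we have $\EE|\tilde u_r|^2\leq t^2J/(t-s)^2$. It\^o's formula and (\ref{eq_hj}) give
\begin{align*}
\EE U(t,\tilde Y_t)-\EE U(s,\tilde Y_s)&=\EE\int_s^t\Big(\nabla U(r,\tilde Y_r)\cdot\tilde u_r-\tfrac12|\nabla U(r,\tilde Y_r)|^2\Big)dr\\
&\leq\frac12\int_s^t\EE|\tilde u_r|^2dr\leq\frac{t^2J}{2(t-s)}.
\end{align*}
The left-hand side equals $P_t(g\log g)(x)/P_tg(x)-P_s(\log P_{t-s}g)(x)$, and (\ref{eq_local}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conv}]
Let $g$ be as in Lemma \ref{lem_local} with $\int g\,d\mu_t=1$. Put $H=\int g\log g\,d\mu_t$ and $\eta=\eta_{\KL}(\mu,s)$. The measure $\nu=(P_tg)\mu$ is a probability measure, and $D(\nu\|\mu)\leq H$ by Jensen's inequality. Integrating (\ref{eq_local}) against $\mu$, we find
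$$ H\leq\int\log P_{t-s}g\,d\nu_s+\frac{t^2}{2(t-s)}\int\frac{|\nabla g|^2}g\,d\mu_t. $$
Since $\int P_{t-s}g\,d\mu_s=1$, the variational formula for the KL divergence gives
$$ \int\log P_{t-s}g\,d\nu_s\leq D(\nu_s\|\mu_s)\leq\eta\,D(\nu\|\mu)\leq\eta H. $$
Hence
$$ H\leq\frac{t^2}{2(t-s)(1-\eta)}\int\frac{|\nabla g|^2}g\,d\mu_t. $$
Take $g$ proportional to $f^2+\varepsilon$, with $f$ smooth and compactly supported, and let $\varepsilon\to0$. We obtain (\ref{eq_lsi}) for such $f$, with the asserted constant. As $\mu_t$ has a smooth positive density, these functions are dense in the Sobolev space $H^1(\mu_t)$, and Fatou's lemma extends the inequality to all of that space.
\end{proof}

\subsection{Proof of Corollary \ref{cor_blur}}

The data processing inequality shows that $\eta_{\KL}(\mu,r+s)\leq\eta_{\KL}(\mu_r,s)$. Let $r\geq0$ and $K>\CG(\mu_r)$. Theorem \ref{thm_sdpi}, applied to $\mu_r$, gives
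$$ \eta_{\KL}(\mu,r+11K)\leq\frac{e^{5/3}}{11}<\frac12. $$
Thus $s_\mu^{\KL}\leq r+11\,\CG(\mu_r)$ for all $r$, which proves the upper bound in (\ref{eq_blur}). Conversely, if $\eta_{\KL}(\mu,s)\leq1/2$, then Theorem \ref{thm_conv} with $t=2s$ gives $\CG(\mu_{2s})\leq\CLS(\mu_{2s})\leq8s$. Hence $\tau(\mu)\leq10s$, which proves the lower bound.

We turn to (\ref{eq_thr}). If $\eta_{\KL}(\mu,s)<1$, then $\CLS(\mu_t)<\infty$ for all $t>s$, by Theorem \ref{thm_conv}. If $\CLS(\mu_s)<\infty$, then $\CLS(\mu_t)\leq\CLS(\mu_s)+t-s$ for $t>s$, since the log-Sobolev constant is subadditive under convolution \cite{Ch}. Proposition \ref{prop_int} then gives $\eta_{\KL}(\mu,t)<1$ for all $t>s$. \qed

\appendix
\section{Proof of Lemma \ref{lem_db}}

Let $p_t$ be the density of $\mu_t$. Both $p_t$ and $p_tf_t$ are smooth positive solutions of $\partial_t=\frac12\Delta$ on $(0,\infty)\times\RR^n$. The chain rule, applied to the function $(u,p)\mapsto p\,\vphi(u/p)$, gives
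\begin{equation}
\left(\partial_t-\tfrac12\Delta\right)\big(p_t\,\vphi(f_t)\big)=-\tfrac12\,p_t\,\vphi''(f_t)|\nabla f_t|^2.
\label{eq_chain}
\end{equation}
Let $\chi:\RR^n\to[0,1]$ be smooth, compactly supported, radially non-increasing and equal to one near the origin. Put $\chi_R(y)=\chi(y/R)$. Multiply (\ref{eq_chain}) by $\chi_R$, integrate over $[a,b]\times\RR^n$, and move the Laplacian onto $\chi_R$:
\begin{align*}
\int\chi_R\,\vphi(f_a)\,d\mu_a-\int\chi_R\,\vphi(f_b)\,d\mu_b
&=\frac12\int_a^b\int\chi_R\,\vphi''(f_t)|\nabla f_t|^2d\mu_t\,dt\\
&\quad-\frac12\int_a^b\int(\Delta\chi_R)\,\vphi(f_t)\,d\mu_t\,dt.
\end{align*}
Each $f_t$ is an average of values of $f$, so $\vphi(f_t)$ is uniformly bounded and the last term is $O(R^{-2})$. Let $R\to\infty$, using dominated convergence on the left and monotone convergence in the first term on the right. Since $\int f_t\,d\mu_t=\int fd\mu$ for all $t$, the limit of the left-hand side is $\Ent^\vphi_{\mu_a}(f_a)-\Ent^\vphi_{\mu_b}(f_b)$. \qed

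\end{document}
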